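\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Dfi}{Definition}
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{\textbf{A mountain pass alternative for Caccioppoli sets and the existence of prescribed-mean-curvature hypersurfaces}}
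\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Bellettini and Wickramasekera that a closed Riemannian manifold of dimension $n+1\geq 3$ contains, for every non-negative Lipschitz function $g$, a two-sided quasi-embedded hypersurface of mean curvature $g$ with a singular set of dimension at most $n-7$. The sign of $g$ plays no part in our argument. We divide the Caccioppoli sets below the mountain pass level into two classes, according to whether they can be reached from the empty set without climbing to that level. If no change within a small ball takes a set from one class to the other, then some set at the mountain pass level minimises the energy in all small balls, and its boundary is a solution. Otherwise the direct method gives boundaries that are stable outside arbitrarily small balls, and these converge to a solution. The compactness theorem needed for this last step is proved in full, and only classical results are quoted.
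\end{abstract}

\tableofcontents

\section{Introduction}

This article is devoted to a proof of the following existence theorem. For $g\geq0$ it is due to Bellettini and Wickramasekera \cite[Theorem 1.1 and Remark 1.4]{BW3}.

\begin{thm}\label{thm:existence}
Let $N$ be a closed Riemannian manifold of dimension $n+1$, $n\geq 2$, and let $g:N\to\R$ be Lipschitz. Then $N$ contains a non-empty quasi-embedded hypersurface $M$, of class $C^{2,\alpha}$ for all $\alpha\in(0,1)$, with the following properties:
\begin{itemize}
\item[{\rm (i)}] $M$ is the image of a two-sided immersion with a continuous unit normal $\nu$ and mean curvature vector $g\nu$;
\item[{\rm (ii)}] $\overline M\setminus M$ is empty if $n\leq 6$, is finite if $n=7$, and has Hausdorff dimension at most $n-7$ if $n\geq 8$;
\item[{\rm (iii)}] if $g$ has no zeros, then $M$ agrees $\Hn$-a.e.\ with the reduced boundary of a Caccioppoli set with inner normal $\nu$, and the non-embedded points of $M$ lie locally in an $(n-1)$-dimensional $C^1$ submanifold.
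\end{itemize}
\end{thm}

\begin{oss}
The term \emph{quasi-embedded} has the same meaning as in \cite{BW3}. If $\iota:S\to N$ is the immersion in (i), then near each of its points $M=\iota(S)$ consists of one or two embedded disks, each the image of a disk in $S$. When there are two, they are tangent wherever they meet and each stays on one side of the other.
\end{oss}

\subsection{The role of minimisation in the proof}

Hypersurfaces of mean curvature $g$ are the critical points of
\[
J(E)=P(E)-\int_E g ,
\]
where $P(E)$ is the perimeter of the Caccioppoli set $E\subset N$. The sets $\emptyset$ and $N$ are separated by a mountain pass for $J$, of height $W$ say. The existing proofs first produce a varifold at this height, and most of their effort goes into showing that it is regular.

In \cite{BW3} the varifold is a limit of Allen--Cahn solutions. Its regularity comes from the theory of stable integral varifolds in \cite{BW1}, \cite{BW2}, which extends \cite{Wic}. A second construction, by parabolic flow, deals with the possibility that the limit is minimal, and a further approximation passes from positive $C^{1,1}$ functions to Lipschitz ones. The Almgren--Pitts route (see Remark~\ref{oss:AP}) requires a pull-tight, the construction of an almost minimising varifold, and the gluing of successive replacements.

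We use none of these tools, because we never have to examine a min-max varifold. Every hypersurface that we construct is the boundary of a set minimising $J$ in small balls, or a limit of such boundaries that are also stable. We work throughout with the given function $g$. In return, we do not claim that $M$ always has energy $W$, and we obtain no information on the Allen--Cahn limits studied in \cite[Theorem 1.2]{BW3}.

\subsection{An outline of the argument}

Let $\X_0$ consist of the sets that can be joined to $\emptyset$ by an $L^1$-continuous path on which $\sup J<W$, and let $\X_1$ consist of all other sets with $J<W$. An \emph{$r$-bridge} is a pair of sets, one in $\X_0$ and one in $\X_1$, that differ only within a ball of radius $r$. There are three steps.

\begin{itemize}
\item[]{\sc step (i).} If for some $r$ there is no $r$-bridge, we find a set $E$ with $J(E)=W$ that minimises $J$ in all small balls. Its boundary is the required hypersurface.

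\item[]{\sc step (ii).} Given an $r$-bridge, we freeze both of its sets in the ball of radius $2r$ and minimise $J$ over their common part outside, subject to the pair remaining a bridge. The minimiser is stable outside that ball. Its boundary must reach a distance $\rho$ from the centre, with $\rho$ independent of $r$, since otherwise the two sets would lie in the same class.

\item[]{\sc step (iii).} As $r\to0$ these stable boundaries converge to a non-zero limit, which is the required hypersurface. The point to which the frozen balls shrink is harmless because $n\geq2$.
\end{itemize}

{\sc Step (iii)} is Theorem~\ref{thm:limit}. {\sc Steps (i)} and {\sc (ii)} make up Proposition~\ref{Prop:alternative}, which can be read independently of Section~\ref{sec:limits}. The two remarks below describe earlier work and what we take from it.

\begin{oss}\label{oss:AP}
The case $g\equiv0$ goes back to Almgren, Pitts \cite{Pit} and Schoen--Simon \cite{SS}. By the same method Zhou--Zhu treated constant $g$ \cite{ZZ1} and generic smooth $g$ \cite{ZZ2} for $n\leq6$, and Dey \cite{D} treated constant $g$ for all $n$. Non-generic smooth functions have been reached by approximation, by Stryker \cite{Str} in low dimensions and by Chambers--Dey--Liokumovich--Zhou--Zhu \cite[Section 2]{CDLZZ} in all dimensions, the latter using the compactness theorem of \cite{BW2}. Thus for smooth $g$ it is already known that no sign condition is needed.
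\end{oss}

\begin{oss}\label{oss:credit}
The closest precedent for our alternative is the work of Chodosh--Liokumovich--Spolaor \cite{CLS}. For $g\equiv 0$ they find a min-max hypersurface that must be stable if it has a point where it is not homotopically minimising to either side. See also \cite{BM} for local minimality in the case of constant $g$ and positive Ricci curvature. Both papers take the regularity of the min-max hypersurface as known, whereas here the alternative is the source of regularity.

Looking for either a local minimum or a point in the closure of two components of a sublevel set is an idea from abstract critical point theory; see Pucci--Serrin \cite{PS}. Lemma~\ref{lem:chain} is a simple form of the cell-by-cell interpolation of Almgren and Pitts, and the constrained minimisation in {\sc step (ii)} is related to Pitts's construction of replacements \cite{Pit}.

The methods of Section~\ref{sec:limits} are known. The tilt estimate is Bellettini's De Giorgi iteration \cite{B1}, adapted to a Riemannian metric and Lipschitz mean curvature. The slicing and dimension reduction arguments follow Schoen--Simon \cite{SS}. Orientations are followed in the limit by means of oriented varifolds, as in \cite{Hut} and \cite{B2}.
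\end{oss}

\section{Preliminaries: Caccioppoli sets, minimisers and classical regularity results}\label{sec:prelim}

We may assume that $N$ is connected. We write $\Nb_r(x)$ for open geodesic balls in $N$, and $B_r$, $B^n_r$ for the open balls about the origin in $\R^{n+1}$, $\R^n$. The multiplicity one varifold of a rectifiable set $\Sigma$ is $|\Sigma|$, and $A$ denotes the second fundamental form.

\subsection{Caccioppoli sets and minimisers}

Let $\X$ be the space of Caccioppoli sets in $N$, with the metric $\Vol(E\sd F)$. Each set is represented by its points of density one. We write $\p^*E$ for the reduced boundary, $\p E$ for its closure, $\nu$ for the inner normal, and $J(E;Q)=P(E;Q)-\int_{E\cap Q}g$.

The following facts can be found in \cite[Chapters 12--16]{Mag}. The functional $J(\,\cdot\,;Q)$ is lower semicontinuous if $Q$ is open, and the sublevel sets $\{J\leq c\}$ are compact. If $Q$ is a Boolean combination of finitely many small geodesic balls whose boundary spheres carry no perimeter of $E$ or of $F$, then, with $\p Q$ the topological boundary,
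\begin{equation}\label{eq:glue}
J\big((E\cap Q)\cup(F\setminus Q)\big)\leq J(F)+J(E;Q)-J(F;Q)+\Hn\big(\p Q\cap(E\sd F)\big).
\end{equation}

\begin{Dfi}[{\sc minimisers and local minimisers}]\label{def:min}
Let $U$ be open. A set $G$ is a \emph{minimiser in $U$} if $J(G)\leq J(F)$ whenever $F\sd G\Subset U$. It is a \emph{local minimiser in $U$} if, for some $\eta>0$, this holds for all such $F$ with $\Vol(F\sd G)<\eta$.
\end{Dfi}

A local minimiser in $U$ is a minimiser in every sufficiently small ball contained in $U$. The next theorem, due to De Giorgi, Simons, Federer, Massari and Tamanini, therefore applies to it. See \cite[Chapters 21, 26 and 28]{Mag}, and \cite{Tam}, \cite[Section 3]{Mor} for versions that cover Riemannian metrics.

\begin{thm}\label{thm:minimisers}
Let $G$ be a minimiser in a neighbourhood of each point of $U$.
\begin{itemize}
\item[{\rm (a)}] The varifold $|\p^*G|$ has generalised mean curvature $g\nu$ in $U$, and $\p^*G\cap U$ is an embedded $C^1$ hypersurface. The singular set $(\p G\setminus\p^*G)\cap U$ is closed in $U$. It is empty if $n\leq6$, discrete if $n=7$, and of dimension at most $n-7$ if $n\geq8$.
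\item[{\rm (b)}] The dilations of $G$ about a point of $\p G\cap U$ subconverge to a perimeter minimising cone, and the boundaries converge as varifolds. If the cone is a half-space, the point is not singular.
\item[{\rm (c)}] The perimeter minimising cones in $\R^{n+1}$ that are singular at the origin form a compact family in $L^1_{\rm loc}$.
\end{itemize}
\end{thm}

In coordinates, an oriented graph of mean curvature $g\nu$ solves an equation
\begin{equation}\label{eq:graph}
\operatorname{div}a(x,u,Du)=b_\pm(x,u,Du),
\end{equation}
where the sign records the orientation, $a$ is smooth and $b_\pm$ is locally Lipschitz. The equation is uniformly elliptic for bounded $Du$. By standard theory \cite{GT}, Lipschitz weak solutions lie in $W^{3,q}_{\rm loc}$ for all $q<\infty$, and hence in $C^{2,\alpha}_{\rm loc}$ for all $\alpha<1$, with interior estimates. The difference of two solutions with the same orientation solves a linear elliptic equation with locally bounded coefficients. By the strong maximum principle, \emph{two ordered solutions with the same orientation coincide if they touch}.

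\subsection{Further GMT preliminaries}

For integral varifolds of bounded generalised mean curvature we use the monotonicity formula, Allard's compactness theorem and the existence of tangent cones \cite{A}, \cite{Sim}. By monotonicity, convergence of such varifolds with a uniform mean curvature bound implies local Hausdorff convergence of their supports.

The \emph{spine} of a stationary cone $\C$ is the subspace of translations preserving it. The spine of a tangent cone to $\C$ at $z$ contains both $z$ and the spine of $\C$. We call $\C$ \emph{planar} if it is supported in a hyperplane. We also need three classical theorems.

\begin{thm}\label{thm:classical}
\begin{itemize}
\item[{\rm (a)}] {\rm (Almgren's stratification; see \cite{Whi}.)} Let $V$ be an integral varifold of bounded generalised mean curvature. The points of $\spt\|V\|$ at which every tangent cone has a spine of dimension at most $k$ form a set of Hausdorff dimension at most $k$.
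\item[{\rm (b)}] {\rm (Simons \cite{SJ}.)} Let $2\leq m\leq6$. Suppose that the cone over a closed connected embedded minimal hypersurface of $\mathbb S^m$ satisfies $\int|A|^2\varphi^2\leq\int|\nabla\varphi|^2$ for all $\varphi$ compactly supported away from the vertex. Then the cone is a hyperplane.
\item[{\rm (c)}] {\rm (Michael--Simon \cite{MS}.)} On a $C^2$ hypersurface immersed in $\R^{n+1}$ with mean curvature $H$, every compactly supported Lipschitz function $\psi\geq0$ satisfies
\[
\Big(\int\psi^{\frac n{n-1}}\Big)^{\frac{n-1}n}\leq C(n)\int\big(|\nabla\psi|+|H|\psi\big).
\]
\end{itemize}
\end{thm}

\section{Regularity of limits of local minimisers}\label{sec:limits}

\subsection{Main theorem}

\begin{thm}\label{thm:limit}
Let $\rho>0$, $r_i\to0$ and $p_i\in N$. For each $i$ let $G_i$ be a local minimiser in $N\setminus\overline{\Nb_{r_i}(p_i)}$ with $\p G_i\not\subset\Nb_\rho(p_i)$, and suppose that $\sup_iP(G_i)<\infty$. Then $N$ contains a hypersurface $M$ as in Theorem~\ref{thm:existence}.
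\end{thm}

The proof is in Section~\ref{sec:limitproof}. It rests on the fact that a stable boundary which is weakly close to a hyperplane splits into graphs, and we establish this first.

\subsection{Stability inequality and the tilt estimate}

\begin{lem}\label{lem:stability}
Let $G$ be a local minimiser in $U$, and put $\Lambda=\Lip g+\sup|\Ric|$. Then every compactly supported Lipschitz function $\varphi$ on $\p^*G\cap U$ satisfies
\begin{equation}\label{eq:stability}
\int|A|^2\varphi^2\leq\int\big(|\nabla\varphi|^2+\Lambda\varphi^2\big).
\end{equation}
\end{lem}

\begin{proof}
We may take $\varphi\in C^1_c$. Let $G_t$ be obtained by moving $\p^*G$ to the normal graph $\exp(t\varphi\nu)$. Then
\[
P(G_t)-P(G)=-t\int g\varphi+\frac{t^2}2\int\Big(|\nabla\varphi|^2+\big(g^2-|A|^2-\Ric(\nu,\nu)\big)\varphi^2\Big)+o(t^2).
\]
The normal exponential map has Jacobian $1-gs+O(s^2)$ at height $s$, so
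\[
\int_Gg-\int_{G_t}g\leq t\int g\varphi+\frac{t^2}2\int(\Lip g-g^2)\varphi^2+o(t^2).
\]
Add the two lines and use $J(G_t)\geq J(G)$ for small $t$.
\end{proof}

A \emph{good chart} is the ball $B_4$, equipped with a smooth metric that is within a small fixed constant $c(n)$ of the Euclidean metric in $C^3$, and with a prescribing function satisfying $\sup|g|+\Lip g\leq1$. Multiplying lengths by $1/s$ replaces $g$ by $sg$ and $\Lambda$ by $s^2\Lambda$. Thus normal coordinates on $N$ give good charts after a large dilation, possibly followed by a rotation and a bounded translation.

In a good chart let $e=\nabla x_{n+1}/|\nabla x_{n+1}|$. The \emph{tilt} of a hyperplane with unit normal $\nu$ is
\[
\theta=|e^\top|=\sqrt{1-\langle\nu,e\rangle^2}.
\]
It vanishes exactly on horizontal hyperplanes.

Let $Z\subset B_4$ be relatively closed and let $S$ be a hypersurface immersed in $B_4\setminus Z$. We call $Z$ \emph{negligible} if there are Lipschitz functions $\eta_l:B_4\to[0,1]$, each vanishing near $Z\cap\overline B_3$, with $\eta_l\to1$ a.e.\ on $S$ and $\int_S|\nabla\eta_l|^2\to0$. Suppose that, for some constant $K$, the area of $S$ is at most $Ks^n$ in all small balls of radius $s$ centred on $Z\cap\overline B_3$. Then the usual cut-off functions show that $Z$ is negligible if $\mathcal H^{n-2}(Z)=0$, or if $Z$ is a single point (with a logarithmic cut-off when $n=2$). In particular the singular set of a local minimiser is negligible.

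\begin{lem}[Tilt estimate]\label{lem:tilt}
For each $\e\in(0,\frac1{4n}]$ there is $\delta=\delta(n,\e)>0$ with the following property. In a good chart, let $\iota:S\to B_4\setminus Z$ be a proper two-sided $C^2$ immersion of finite area and mean curvature $g\nu$. Assume that \eqref{eq:stability} holds on $S$ and that $Z$ is negligible. If $\int_{\iota^{-1}(B_2)}\theta^2\leq\delta$, then $\theta\leq\e$ on $\iota^{-1}(B_1)$.
\end{lem}

\begin{proof}
All constants depend only on $n$ and $\e$. Put $f=\langle\nu,e\rangle$, which lies in $W^{2,q}_{\rm loc}$ by the regularity of solutions of \eqref{eq:graph}. The fields $\nabla e$, $\nabla^2e$, the ambient curvature and the gradient of the mean curvature are bounded. The Weingarten and Codazzi equations therefore give, almost everywhere,
\[
\nabla f=-Ae^\top+O(1),\qquad \Delta f=-|A|^2f+O(1+|A|).
\]
Since $|\operatorname{tr}A|\leq1$, the operator norm of $A$ is at most $\sqrt{1-1/n}\,|A|+1$. Using $\theta\nabla\theta=-f\nabla f$, we obtain on $\{\theta>\e/2\}$
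\begin{equation}\label{eq:gradtheta}
|\nabla\theta|\leq\frac{|\nabla f|}\theta\leq\sqrt{1-1/n}\,|A|+C .
\end{equation}
On the same set $\theta\Delta\theta=-f\Delta f-|\nabla f|^2-|\nabla\theta|^2=-f\Delta f-|\nabla f|^2/\theta^2$, and so
\[
\theta\big(\Delta\theta+|A|^2\theta\big)\geq|A|^2-\Big(1-\frac1n\Big)|A|^2-C(1+|A|)\geq\frac{|A|^2}{2n}-C .
\]
Let $k\in[\e/2,\e]$ and $w=(\theta-k)_+$. Dividing by $\theta\in(\e/2,1]$ and using $k\leq\frac1{4n}$ gives
\begin{equation}\label{eq:subsol}
\Delta\theta+|A|^2w\geq\frac{|A|^2}{4n}-C\qquad\text{on }\{\theta>k\}.
\end{equation}

Let $\varphi\geq0$ be Lipschitz with compact support in $S$, and test \eqref{eq:stability} with $w\varphi$. Integration by parts gives $\int|\nabla(w\varphi)|^2=\int(w^2|\nabla\varphi|^2-w\varphi^2\Delta\theta)$. Hence
\[
\int w\varphi^2\big(\Delta\theta+|A|^2w\big)\leq\int w^2\big(|\nabla\varphi|^2+\Lambda\varphi^2\big),
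\]
and by \eqref{eq:subsol} and $w\leq1$,
\begin{equation}\label{eq:cacc}
\int w^2|A|^2\varphi^2\leq\int w|A|^2\varphi^2\leq C\int_{\{\theta>k\}}\big(\varphi^2+|\nabla\varphi|^2\big).
\end{equation}
The Euclidean mean curvature of $S$ is at most $C(1+|A|)$ in absolute value. We apply Theorem~\ref{thm:classical}(c) to $w^2\varphi$, and then use \eqref{eq:gradtheta}, Cauchy--Schwarz and \eqref{eq:cacc}. With $a$ the area of $\{\theta>k,\ \varphi>0\}$, this gives
\begin{equation}\label{eq:sobolev}
\Big(\int(w^2\varphi)^{\frac n{n-1}}\Big)^{\frac{n-1}n}
\leq C\int_{\{\theta>k\}}\big(\varphi+|\nabla\varphi|+w|A|\varphi\big)
\leq Ca^{\frac12}\Big(\int_{\{\theta>k\}}\big(\varphi^2+|\nabla\varphi|^2\big)\Big)^{\frac12}.
\end{equation}

For $j\geq0$ put $k_j=\e(1-2^{-j-1})$ and $s_j=1+2^{-j}$, and let $a_j$ be the area of $\{\theta>k_j\}\cap\iota^{-1}(B_{s_j})$. Let $\varphi_j$ be a cut-off function equal to $1$ on $B_{s_{j+1}}$ and to $0$ outside $B_{s_j}$, with $|\nabla\varphi_j|\leq C2^j$. Take $k=k_j$ and $\varphi=\varphi_j\eta_l$ in \eqref{eq:sobolev} and let $l\to\infty$. The result is
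\[
(k_{j+1}-k_j)^2\,a_{j+1}^{\frac{n-1}n}\leq C2^ja_j,\qquad\text{so that}\qquad a_{j+1}\leq\big(C8^ja_j\big)^{\frac n{n-1}}.
\]
Since $a_0\leq4\delta/\e^2$, induction gives $a_j\leq8^{-nj}a_0$ if $\delta$ is small. The open set $\{\theta>\e\}\cap\iota^{-1}(B_1)$ then has zero area, so it is empty.
\end{proof}

\subsection{Decomposition into graphs}

There is $\e_0(n)>0$ such that a perimeter minimising cone in $\R^{n+1}$ with $\theta\leq\e_0$ a.e.\ on its non-empty boundary is a half-space. Otherwise Theorem~\ref{thm:minimisers}(c) would give, in the limit, a singular cone whose characteristic function depends only on $x_{n+1}$, which is absurd. Fix $\e\leq\min\{\e_0,\frac1{4n}\}$ so small that, in any good chart, hyperplanes of tilt at most $2\e$ have slope at most $1$. Let $\delta$ be given by Lemma~\ref{lem:tilt}.

\begin{Dfi}[{\sc flat varifolds}]\label{def:flat}
A varifold $V$ is \emph{flat} in a good chart if
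\[
\spt\|V\|\cap\overline B_3\subset\{|x_{n+1}|<1/4\}\qquad\text{and}\qquad\int_{\overline B_3}\theta^2\,dV<\delta .
\]
\end{Dfi}

Flatness is an open condition under convergence of the metrics and of integral varifolds with uniformly bounded mean curvature.

\begin{lem}\label{lem:sheets}
Let $G$ be a local minimiser in a good chart, with $|\p^*G|$ flat. Then, in the cylinder $B^n_{1/2}\times(-\frac12,\frac12)$, the set $\p G$ is a finite union of disjoint graphs over $B^n_{1/2}$ of solutions of \eqref{eq:graph} with $|u|<1/4$ and $|Du|\leq1$. Consecutive graphs have opposite orientations.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:stability} and~\ref{lem:tilt}, $\theta\leq\e$ on $\p^*G\cap B_1$. This bound passes to the tangent cones at points of $\p G\cap B_1$. They are therefore half-spaces, and $\p G$ has no singular points in $B_1$. Vertical projection from the part of $\p G$ in the cylinder to $B^n_{1/2}$ is thus a proper local diffeomorphism, that is, a finite covering. Ordering each fibre by height splits the covering into graphs. The orientations alternate because the characteristic function of $G$ jumps across each graph.
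\end{proof}

\begin{oss}\label{oss:sheets}
Suppose that the boundaries of a sequence of local minimisers in good charts converge to a flat varifold, the metrics converging smoothly and the prescribing functions uniformly. Then Lemma~\ref{lem:sheets} applies to all but finitely many of them, and the area bound controls the number of graphs. By the interior estimates for \eqref{eq:graph}, every subsequence has a further subsequence along which the graphs converge in $C^2_{\rm loc}$ to ordered oriented solutions $u^1\leq\dots\leq u^m$. We then say that the boundaries \emph{converge graphically} in the cylinder.
\end{oss}

\subsection{Proof of Theorem~\ref{thm:limit}}\label{sec:limitproof}

Let $\pi:UN\to N$ be the unit tangent bundle. The \emph{lift} of a hypersurface with unit normal $\nu$ is the image of its area measure under $x\mapsto(x,\nu(x))$. After passing to a subsequence, $p_i\to p$, $G_i\to G$ in $\X$, and the lifts of $\p^*G_i$ converge over $N\setminus\{p\}$ to a finite measure $\widetilde V$. We give the fibre over $p$ no mass. Let $V$ be the varifold obtained from $\widetilde V$ by forgetting orientations.

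In $N\setminus\{p\}$ the varifold $V$ is integral, with mean curvature bounded by $\sup|g|$. It is non-zero, by the monotonicity formula applied at a point of $\p G_i\setminus\Nb_\rho(p_i)$.

\medskip
\noindent\emph{Step 1: $V$ has bounded mean curvature in all of $N$.}
The inequality
\[
|\delta V(X)|\leq\sup|g|\int|X|\,d\|V\|
\]
holds for $C^1$ vector fields supported away from $p$. If merely $X(p)=0$, then cutting $X$ off in $\Nb_s(p)$ makes an error of at most $C\|V\|(\Nb_{s}(p))$, which tends to $0$ with $s$. So the inequality holds for these fields too. They include the radial fields used to prove the monotonicity formula at $p$, and therefore
\begin{equation}\label{eq:growth}
\|V\|(\Nb_s(p))\leq Cs^n .
\end{equation}
For an arbitrary $X$ the cut-off error is now at most $Cs^{n-1}$, which also tends to $0$.

\medskip
\noindent\emph{Step 2: the immersion.}
Call $y\in\spt\|V\|$ \emph{regular} if, over some coordinate cylinder about $y$, the measure $\widetilde V$ is the sum of the lifts of finitely many ordered oriented $C^2$ graphs of mean curvature $g\nu$. Let $M$ be the set of regular points. It is open in $\spt\|V\|$, so $Z=\spt\|V\|\setminus M$ is compact and contains $\overline M\setminus M$.

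Given $y\in M$, shrink the cylinder until only the graphs through $y$ remain. Those with the same orientation coincide, by the strong maximum principle. We are left with one oriented disk, or with two ordered disks of opposite orientations. In the second case the disks are tangent wherever they meet, and their lifts have disjoint supports.

Consequently $S=\spt\widetilde V\cap\pi^{-1}(M)$ is an embedded $C^1$ submanifold of $UN$, on which $\widetilde V$ has locally constant multiplicity. The disks give $S$ an atlas of class $C^{2,\alpha}$ for every $\alpha<1$. The map $\iota=\pi|_S$ is a proper immersion into $N\setminus Z$, with continuous unit normal $\nu(x,v)=v$ and mean curvature $g\nu$. Its image $M$ is quasi-embedded.

It remains to bound $Z$. If $y\neq p$ and some tangent cone to $V$ at $y$ is planar, then $V$ is flat in a good chart centred at $y$ whose closure avoids $p$. By Remark~\ref{oss:sheets}, the boundaries $\p G_i$ converge graphically near $y$, and so $y\in M$.

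\medskip
\noindent\emph{Step 3: a non-planar tangent cone to $V$, at any point including $p$, has a spine of dimension at most $n-7$.}
By a \emph{blow-up} we mean a tangent cone to $V$ or, inductively, a tangent cone to a blow-up at a non-zero point of its support. By a diagonal argument, each blow-up is the varifold limit in $\R^{n+1}\setminus\{0\}$ of the reduced boundaries $\Sigma_i$ of translated and dilated copies of some of the $G_i$. Here the metrics tend smoothly to the Euclidean metric, and the prescribing functions and the constants $\Lambda$ tend to $0$. The copies are eventually local minimisers near any given compact subset of $\R^{n+1}\setminus\{0\}$.

Suppose there is a non-planar blow-up, and choose one, $\C$, whose spine has the largest possible dimension $k$. Then $k\leq n-1$, and we must show that $k\leq n-7$. After a rotation, $\C=\C'\times\R^k$.

By maximality of $k$, all tangent cones to $\C$ at points off the spine are planar. Near such points the $\Sigma_i$ converge graphically to ordered minimal graphs, any two of which coincide or are disjoint. So, off the spine, $\C$ is a smooth embedded minimal hypersurface with locally constant multiplicity. Passing to the limit in \eqref{eq:stability} shows that each of its components is stable. The same then holds for $\C'$ away from the origin, as one sees by using cut-off functions on large balls of $\R^k$.

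If $2\leq n-k\leq6$, Theorem~\ref{thm:classical}(b) shows that each component of the link of $\C'$ is an equator. Two equators always meet, so $\C$ is planar, a contradiction.

Suppose now that $k=n-1$. Then $\C'$ is supported on finitely many rays in $\R^2$, which do not form a single line. Let $D\subset\R^2$ be the closed unit disk, let $Y$ be a closed ball in $\R^{n-1}\setminus\{0\}$, and put $K=D\times Y$. Write $\nu_0$ and $A_0$ for the Euclidean inner normal and second fundamental form of $\Sigma_i$.

The integrals $\int_{\Sigma_i\cap K}|A_0|^2$ are bounded, by \eqref{eq:stability} and the negligibility of the singular sets. For each $\tau>0$, we have $A_0\to0$ uniformly on the part of $\Sigma_i\cap K$ at distance at least $\tau$ from the spine. The remaining part has area at most $C\tau+o(1)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:L1}
\int_{\Sigma_i\cap K}|A_0|\to0 .
\end{equation}

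Let $i$ be large. For a.e.\ $y\in Y$ the disk $D\times\{y\}$ misses the singular set, which is $\mathcal H^{n-1}$-null, and is transverse to $\Sigma_i$, by Sard's theorem. The slice then consists of disjoint embedded loops and arcs. By graphical convergence near $\p D\times Y$, each endpoint of an arc is close to one of the rays, and each ray has at least one endpoint close to it.

Some arc must join rays with unit directions $a$ and $b\neq-a$, where $b=a$ is allowed. Otherwise the rays would contain two different lines, and the corresponding arcs would cross. Along this arc the projection of $\nu_0$ to $\R^2$ is a nowhere vanishing normal field. The unit tangent of the arc is close to $-a$ at the start and to $b$ at the end. Hence the values of $\nu_0$ at the two endpoints differ by $|a+b|+o(1)$, uniformly in $y$. The integral of $|A_0|$ over the slice is therefore at least a constant $c(\C)>0$. Integrating over $Y$ by the coarea formula contradicts \eqref{eq:L1}. This proves that $k\leq n-7$.

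\medskip
\noindent\emph{Step 4: the singular set when $n\geq7$.}
By Steps 2 and 3 and Theorem~\ref{thm:classical}(a), $\dim_{\mathcal H}Z\leq n-7$.

Let $n=7$, and suppose that points $y_j\in Z\setminus\{y\}$ converge to $y$. Dilate about $y$ by $1/\dist(y_j,y)$. Along a subsequence we obtain a tangent cone $\C$, and the images of the $y_j$ converge to a unit vector $z\in\spt\|\C\|$. The tangent cones to $\C$ at $z$ are blow-ups with non-trivial spine, so they are planar by the proof of Step 3. Thus $\C$ is flat in a good chart centred at $z$ whose closure avoids the origin. By openness, for large $j$ the varifold $V$ is flat in a good chart centred at $y_j$ whose closure avoids $p$. Then $y_j\in M$, a contradiction. So $Z$ is finite.

\medskip
\noindent\emph{Step 5: the point $p$ is removable when $n\leq6$.}
Now all tangent cones are planar, so $Z\subset\{p\}$ and the convergence is graphical near every point of $\spt\|V\|\setminus\{p\}$. Assume that $p\in\spt\|V\|$, and put $S'=S\setminus\pi^{-1}(p)$.

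The stability inequality holds on $S'$. To see this, extend a given $\varphi\in C^1_c(S')$ to a function $\Phi\in C^1_c(UN\setminus\pi^{-1}(p))$, and test \eqref{eq:stability} on $\p^*G_i$ with $\Phi(x,\nu(x))$. Graphical convergence gives \eqref{eq:stability} on $S'$, weighted by the multiplicity. The weight is constant on each component, so it can be dropped.

Choose a good chart centred at $p$ in which $V$ is flat. The origin is negligible by \eqref{eq:growth}, so Lemma~\ref{lem:tilt} gives $\theta\leq\e$ on $S'$ over $B_1\setminus\{0\}$. On each compact subset of $B_1\setminus\{0\}$, therefore, $\p G_i$ is eventually free of singular points and satisfies $\theta\leq2\e$ and $|x_{n+1}|<1/4$. As in Lemma~\ref{lem:sheets}, for each $\tau>0$ and all large $i$ it splits over $B^n_{1/2}\setminus\overline{B^n_\tau}$ into a bounded number of ordered graphs.

Let $i\to\infty$ and $\tau\to0$ along a diagonal sequence. The vertical axis carries no mass. Hence, over $B^n_{1/2}\times(-\frac12,\frac12)$, the measure $\widetilde V$ is the sum of the lifts of finitely many ordered solutions of \eqref{eq:graph} on $B^n_{1/2}\setminus\{0\}$ with $|Du|\leq1$. Since $n\geq2$, each of these extends to a Lipschitz function on $B^n_{1/2}$. The extension is a weak solution, because cutting off a test function in $B^n_\tau$ makes an error $O(\tau^{n-1})$. It is therefore of class $C^{2,\alpha}$, and $p\in M$.

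\medskip
\noindent\emph{Step 6: conclusion.}
In all dimensions $\Hn(Z)=0$ and $V\neq0$, so $M$ is non-empty. We have proved (i) and (ii) of Theorem~\ref{thm:existence}.

For (iii), suppose that $g$ has no zeros, and let $u\leq u'$ be solutions of \eqref{eq:graph} with opposite orientations. At a contact point their gradients agree and their mean curvature vectors differ, so $D^2(u'-u)\neq0$ there. Near that point the contact set lies in a $C^1$ hypersurface $\{D_l(u'-u)=0\}$ of the domain, for a suitable index $l$. This gives the assertion about non-embedded points.

It also shows that, wherever $\p G_i$ converges graphically, consecutive limit graphs are distinct almost everywhere. So the characteristic function of $G$ jumps across each of them at almost every point, with inner normal $\nu$. The convergence is graphical near $\Hn$-a.e.\ point of $\spt\|V\|$, and $\p^*G\subset\spt\|V\|\cup\{p\}$. Hence $|M|=|\p^*G|$. \qed

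\section{A min-max alternative for Caccioppoli sets}\label{sec:minmax}

A \emph{path} is a continuous map $\gamma:[0,1]\to\X$; the perimeter need not be continuous along it. Its \emph{height} is $\sup_tJ(\gamma(t))$. Let $W$ be the infimum of the heights of paths from $\emptyset$ to $N$. In this section $C$ denotes constants depending only on $N$ and $\sup|g|$, and $r_0$ is a fixed positive number less than the injectivity radius.

\begin{Prop}\label{Prop:alternative}
We have $\max\{J(\emptyset),J(N)\}<W<\infty$. Moreover, there is $\rho>0$ such that at least one of the following holds:
\begin{itemize}
\item[{\rm (a)}] some set $E$ with $J(E)=W$ is a minimiser in every sufficiently small ball of $N$;
\item[{\rm (b)}] for every $r\in(0,\rho/2)$ there are $p\in N$ and a local minimiser $G$ in $N\setminus\overline{\Nb_{2r}(p)}$ with $J(G)<W$ and $\p G\not\subset\Nb_\rho(p)$.
\end{itemize}
\end{Prop}

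We begin with a way of passing from one set to another through changes in small balls.

\begin{lem}\label{lem:chain}
Let $E,F\in\X$ and $0<r<r_0$, and put
\[
L=\max\Big\{J(F),\ J(E)+\frac Cr\Vol(E\sd F)\Big\}.
\]
There is a finite chain $F=F^0,F^1,\dots,F^m=E$ with $J(F^j)\leq L$ for all $j$, in which consecutive sets differ only within a ball of radius $r$. There is also a path from $F$ to $E$ of height at most $L+Cr^n$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_m$ be a maximal $r/2$-separated subset of $N$. The balls $\Nb_{r/2}(x_j)$ cover $N$, and each point lies in at most $C$ of the balls $\Nb_r(x_j)$. By the coarea formula we can choose $s_j\in(r/2,r)$ so that the sphere $\Gamma_j=\p\Nb_{s_j}(x_j)$ carries no perimeter of $E$ or $F$ and
\[
\Hn\big(\Gamma_j\cap(E\sd F)\big)\leq\frac2r\Vol\big(\Nb_r(x_j)\cap(E\sd F)\big).
\]
The cells $Q_j=\Nb_{s_j}(x_j)\setminus\bigcup_{l<j}\Nb_{s_l}(x_l)$ partition $N$, and $\p Q_j\subset\Nb_r(x_j)\cap\bigcup_l\Gamma_l$. Define the cost of $Q_j$ by
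\[
c_j=J(E;Q_j)-J(F;Q_j)+\Hn\big(\p Q_j\cap(E\sd F)\big).
\]
By the bounded overlap, $\sum_jc_j\leq J(E)-J(F)+\frac Cr\Vol(E\sd F)$.

Relabel the cells so that $c_1\leq\dots\leq c_m$. Let $F^j$ agree with $E$ on $Q_1\cup\dots\cup Q_j$ and with $F$ elsewhere. By \eqref{eq:glue},
\[
J(F^j)\leq J(F)+c_1+\dots+c_j .
\]
The right-hand side is a convex function of $j$, so it is largest at $j=0$ or $j=m$. Hence $J(F^j)\leq L$.

Suppose that $F^{j-1}$ and $F^j$ differ within $\Nb_r(x)$. Follow $F^{j-1}\setminus\Nb_t(x)$ as $t$ increases from $0$ to $r$, and then $F^j\setminus\Nb_t(x)$ as $t$ decreases to $0$. Removing a ball of radius at most $r$ raises $J$ by at most $Cr^n$. Concatenating these paths gives the last assertion.
\end{proof}

The lemma shows that $W<\infty$. For small $v>0$, the isoperimetric inequality gives
\[
J(E)\geq cv^{\frac n{n+1}}-v\sup|g|>0=J(\emptyset)\qquad\text{whenever }\Vol(E)=v.
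\]
The same lower bound holds for $J(E)-J(N)$ whenever $\Vol(N\setminus E)=v$. Every path from $\emptyset$ to $N$ passes through sets of both kinds, so $W>\max\{J(\emptyset),J(N)\}$.

\begin{Dfi}[{\sc sides and bridges}]\label{def:sides}
Let $\X_0$ be the family of sets joined to $\emptyset$ by a path of height less than $W$, and let $\X_1=\{J<W\}\setminus\X_0$. We call $\X_0$ and $\X_1$ the two \emph{sides}. An \emph{$r$-bridge} is a pair $(F,F')\in\X_0\times\X_1$ such that $F\sd F'$ is contained in a ball of radius $r$.
\end{Dfi}

The endpoints of a path of height less than $W$ lie on the same side. We have $\emptyset\in\X_0$ and, by the definition of $W$, $N\in\X_1$.

\begin{lem}\label{lem:closed}
If $F_i\to E$ and $\limsup_iJ(F_i)<W$, then $J(E)<W$, and $F_i$ lies on the same side as $E$ for all large $i$.
\end{lem}

\begin{proof}
Put $\ell=\limsup_iJ(F_i)$. By lower semicontinuity $J(E)\leq\ell$. Fix $r$ with $\ell+Cr^n<W$. Lemma~\ref{lem:chain} joins $F_i$ to $E$ by a path of height at most $\ell+Cr^n+o(1)$.
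\end{proof}

\begin{lem}\label{lem:small}
There is $\rho\in(0,r_0)$ such that the following holds whenever $p\in N$ and $J(E)<W$. If $E\subset\Nb_\rho(p)$ then $E\in\X_0$, and if $N\setminus E\subset\Nb_\rho(p)$ then $E\in\X_1$.
\end{lem}

\begin{proof}
Suppose that $E\subset\Nb_\rho(p)$. In normal coordinates at $p$, the sets $E_t=tE$, $0\leq t\leq1$, form a path from $\emptyset$ to $E$. The position vector field $X$ satisfies $|X|\leq\rho$, and its divergence along any hyperplane is at least $n-C\rho$. For small $\rho$ and $t>0$ it follows that
\[
t\frac d{dt}J(E_t)=\int_{\p^*E_t}\big(\operatorname{div}_{\p^*E_t}X+g\langle X,\nu\rangle\big)\geq(n-C\rho)P(E_t)\geq0 .
\]
So the path has height at most $\max\{0,J(E)\}<W$. In the second case, shrinking $N\setminus E$ in the same way joins $E$ to $N$ by a path of height at most $\max\{J(N),J(E)\}<W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:alternative}]
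The bounds on $W$ were proved above. Let $\rho$ be as in Lemma~\ref{lem:small}.

\medskip
\noindent\emph{Case 1: for some $r\in(0,\rho/2)$ there is no $r$-bridge.} We prove (a).

The continuous function $\dist(\,\cdot\,,\X_0)-\dist(\,\cdot\,,\X_1)$ on $\X$ is non-positive at $\emptyset$ and non-negative at $N$. It therefore vanishes somewhere on every path between them. Taking paths whose heights tend to $W$ and using compactness, we find a set $E$ with
\[
J(E)\leq W,\qquad\dist(E,\X_0)=\dist(E,\X_1)=:d .
\]
If $d>0$, then $J\geq W$ at all sets at distance less than $d$ from $E$. So $J(E)=W$ and $E$ is a local minimiser in $N$, which gives (a).

Suppose that $d=0$, so that $E$ is a limit of sets from each side. Then $J(E)=W$. Indeed, if $J(E)<W$, take $F_i\to E$ on the side not containing $E$. For large $i$, the chain from $F_i$ to $E$ given by Lemma~\ref{lem:chain} lies in $\{J<W\}$. It changes side at some step, and that step is an $r$-bridge.

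We claim that $E$ is a minimiser in every ball $\Nb_r(x)$. If not, there is a set $D$ with $D\sd E\Subset\Nb_r(x)$ and $J(D)<W$. Take $F_i\to E$ on the side not containing $D$, with $\sum_i\Vol(F_i\sd E)<\infty$. By the coarea formula there is $s<r$ such that the ball $Q=\Nb_s(x)$ compactly contains $D\sd E$, its boundary carries no perimeter of $E$ or of any $F_i$, and $\Hn(\p Q\cap(F_i\sd E))\to0$. Put
\[
D_i=(D\cap Q)\cup(F_i\setminus Q).
\]
Then $D_i\to D$. By \eqref{eq:glue} and lower semicontinuity in $Q$,
\[
\limsup_iJ(D_i)\leq W+J(D;Q)-J(E;Q)=J(D)<W .
\]
By Lemma~\ref{lem:closed}, $D_i$ is on the same side as $D$ for large $i$. Then $D_i$ and $F_i$ form an $r$-bridge, a contradiction.

\medskip
\noindent\emph{Case 2: for every $r\in(0,\rho/2)$ there is an $r$-bridge.} We prove (b).

Fix such an $r$, and a bridge $(F,F')$ with $F\sd F'\subset\Nb_r(p)$. For any set $G$ that agrees with $F$ in $\Nb_{2r}(p)$, let $G'$ be the set that agrees with $F'$ in $\Nb_{2r}(p)$ and with $G$ outside $\Nb_r(p)$. By the locality of perimeter,
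\begin{equation}\label{eq:offset}
J(G')-J(G)=J(F')-J(F).
\end{equation}
Let $\mathcal K$ be the family of all such $G$ with $G\in\X_0$ and $G'\in\X_1$. It contains $F$.

Take a minimising sequence $G_i$ for $J$ in $\mathcal K$, with $J(G_i)\leq J(F)<W$. By \eqref{eq:offset}, also $J(G_i')\leq J(F')<W$. Along a subsequence $G_i\to G$ and $G_i'\to G'$. Lemma~\ref{lem:closed}, applied to both sequences, shows that $G\in\mathcal K$. Thus $G$ minimises $J$ in $\mathcal K$.

The set $G$ is a local minimiser in $N\setminus\overline{\Nb_{2r}(p)}$. Otherwise there would be sets $D_i\to G$, agreeing with $F$ in $\Nb_{2r}(p)$, with $J(D_i)<J(G)$. Then $D_i'\to G'$, and $J(D_i')<J(G')$ by \eqref{eq:offset}. Lemma~\ref{lem:closed} would put $D_i$ in $\mathcal K$ for large $i$, contradicting the minimality of $G$.

Finally, suppose that $\p G\subset\Nb_\rho(p)$. The complement of this ball is connected, so either $G$ or $N\setminus G$ is contained in the ball. The same is then true of $G'$ or of $N\setminus G'$, respectively. By Lemma~\ref{lem:small}, $G$ and $G'$ lie on the same side, which contradicts $G\in\mathcal K$.
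\end{proof}

\section{Proof of the existence theorem}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Apply Proposition~\ref{Prop:alternative}.

In case (a), the set $E$ is neither $\emptyset$ nor $N$, since $J(E)=W$. So $M=\p^*E$ is non-empty. By Theorem~\ref{thm:minimisers} and the regularity of solutions of \eqref{eq:graph}, it is an embedded $C^{2,\alpha}$ hypersurface with properties (i)--(iii).

In case (b), take a sequence of radii tending to $0$. The corresponding sets $G_i$ satisfy $P(G_i)\leq W+\int_N|g|$, and Theorem~\ref{thm:limit} provides $M$.
\end{proof}

\section{Appendix: index of notation and definitions}

\begin{itemize}
\item $J$, $P$: the energy and the perimeter (Section 1.1).
\item $\X$, $\Nb_r(x)$, $\p^*E$, $\p E$, $|\Sigma|$; spine, planar cone: Section~\ref{sec:prelim}.
\item Minimiser, local minimiser: Definition~\ref{def:min}.
\item Good chart, tilt $\theta$, negligible set: Section 3.2.
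\item Flat varifold, graphical convergence: Definition~\ref{def:flat} and Remark~\ref{oss:sheets}.
\item Path, height, $W$: Section~\ref{sec:minmax}.
\item Sides $\X_0$, $\X_1$, $r$-bridge: Definition~\ref{def:sides}.
\end{itemize}

\end{document}
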